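\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}\def\ZZ{{\mathbb Z}}\def\TT{{\mathbb T}}
\def\PP{{\mathbb P}}\def\QQ{{\mathbb Q}}\def\EE{{\mathbb E}}
\def\scrB{{\mathcal B}}\def\scrC{{\mathcal C}}\def\scrD{{\mathcal D}}
\def\scrL{{\mathcal L}}\def\scrM{{\mathcal M}}\def\scrR{{\mathcal R}}
\def\scrT{{\mathcal T}}\def\scrY{{\mathcal Y}}\def\fZ{{\mathfrak Z}}
\def\SL{\operatorname{SL}}\def\ASL{\operatorname{ASL}}\def\SO{\operatorname{SO}}
\def\diag{\operatorname{diag}}\def\dist{\operatorname{dist}}
\def\Sph{{\mathrm S}^{d-1}}\def\ve{\varepsilon}

\title{Kac's model from hard sphere dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The kinetic limit of a fixed number of small hard spheres on a torus has so far been understood only for two spheres, whose relative motion is a periodic Lorentz gas. We treat any number $N$ of spheres in any dimension $d\geq2$, and show that their velocities converge, for all times, to a jump process driven by independent random lattices. This process is not Markovian. For large $N$, however, it is close in total variation to Kac's stochastic model with one correction: a pair which has just collided does so again at $1/\zeta(d)$ times the usual rate. This answers, in the limit of small diameter, a question of Mischler and Mouhot on the mechanical origin of Kac's model, and yields the spatially homogeneous Boltzmann equation globally in time. The proof combines equidistribution on spaces of lattices with a perturbation of trajectories that acts as a unipotent flow on the lattices created in a collision and leaves the past almost unchanged.
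\end{abstract}

\maketitle

\section{Introduction}

\subsection{The setting}

The hard sphere gas consists of $N$ balls of equal mass and diameter $\rho<\frac12$ on the torus $\TT^d=\RR^d/\ZZ^d$ ($d\geq2$, $N\geq2$), which move freely between elastic collisions. We write $q=(q_1,\ldots,q_N)$ for their centres and $v=(v_1,\ldots,v_N)$ for their velocities. A {\em pair} is an index $\alpha=(i,j)$ with $i<j$, and for any $N$-tuple $x$ we set $x_\alpha=x_i-x_j$. The pair $\alpha$ collides with normal $\omega\in\Sph$ when $q_\alpha=\rho\omega$ mod $\ZZ^d$ and $v_\alpha\cdot\omega<0$. At this moment $v$ is replaced by $R_{\alpha,\omega}v$, where the orthogonal involution $R_{\alpha,\omega}$ of $\RR^{dN}$ changes only $v_i$ and $v_j$, to
\begin{equation}\label{RULE}
v_i'=v_i-(v_\alpha\cdot\omega)\omega,\qquad v_j'=v_j+(v_\alpha\cdot\omega)\omega .
\end{equation}
For almost all initial data this defines the motion for all times, with finitely many collisions in each bounded interval, and the flow preserves Lebesgue measure \cite{Alexander}. Since the time between collisions is of order $\rho^{1-d}$, we consider the right-continuous process
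\begin{equation}
V^\rho(t)=v(\rho^{1-d}t),\qquad t\geq0,
\end{equation}
and measure all collision times on this scale. Initial data will be drawn from a fixed absolutely continuous probability measure, conditioned on the balls being disjoint. The conditioning has no effect as $\rho\to0$.

For $N=2$ the relative motion is a periodic Lorentz gas. Its limit as $\rho\to0$ was established by Marklof and Str\"ombergsson \cite{partI,partII}; see also \cite{CG} for $d=2$, and \cite{LM} for polyhedral scatterers. For $N\geq3$ the obstacles in configuration space are intersecting cylinders, and each collision randomises only $d-1$ of the $dN$ velocity coordinates. To our knowledge no limit theorem for the collision process is available in this case. The closest results concern motion without interaction: the hitting times of several small targets by an integrable flow \cite{DMS}, and the first encounter of two small discs in a Sinai billiard \cite{DN}. A different regime is the Boltzmann-Grad scaling $N\rho^{d-1}\asymp1$, where the Boltzmann equation was derived by Lanford \cite{Lanford} for short times and by Deng, Hani and Ma \cite{DHM1,DHM2} for as long as it has a regular solution; see also \cite{Hua}.

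\subsection{Kac's model}

Kac \cite{Kac} proposed to forget the positions and let the velocities perform a Markov jump process. For hard spheres, $v$ jumps to $R_{\alpha,\omega}v$ at the rate
\begin{equation}\label{KACRATE}
(v_\alpha\cdot\omega)_-\,d\omega ,
\end{equation}
where $x_\pm=\max(\pm x,0)$. The total rate of the pair $\alpha$ is $\sigma\|v_\alpha\|$, with $\sigma$ the volume of the open unit ball $\scrB\subset\RR^{d-1}$. We denote by $\QQ_v$ the law of this process started at $v$. Its convergence to the spatially homogeneous Boltzmann equation as $N\to\infty$ is well understood \cite{Sznitman,MM,Norris}, but the randomness is postulated. Mischler and Mouhot \cite[Sec.~1.4]{MM} pose the problem of proving that, in the Hamiltonian system, the positions do act as hidden variables which render the velocities Markovian.

The answer involves a small modification of the model. Call a pair {\em linked} if the most recent collision of each of its two particles was with the other; at time $0$ no pair is linked. Let $\QQ_v^*$ be the law of the process in which the rate \eqref{KACRATE} of every linked pair is divided by $\zeta(d)$, where $\zeta$ is the Riemann zeta function. At any time this affects at most $N/2$ of the $\binom N2$ pairs.

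\subsection{The velocity process in the limit of small diameter}

\begin{thm}\label{Thm1}
Let $d\geq2$ and $N\geq2$. There are probability measures $\PP_v$ on the piecewise constant paths in $\RR^{dN}$, defined for almost every $v\in\RR^{dN}$, with the following property. For any absolutely continuous probability measure $\Lambda$ on $(\TT^d\times\RR^d)^N$, the law of $V^\rho$ converges weakly to $\int\PP_v\,d\Lambda(q,v)$ as $\rho\to0$, in the Skorokhod topology on $[0,\infty)$.
\end{thm}

For fixed $N$ the limit is {\em not} Kac's process; cf.\ Section \ref{FIRSTSEC}. The next theorem shows how Kac's process emerges when $N$ is large. Each particle then collides at a rate of order $N$, so the natural time interval is $[0,T/N]$.

\begin{thm}\label{Thm2}
Let $T>0$, restrict all processes to $[0,T/N]$, and set $S=\sigma T\|v\|/\sqrt N$. Then for almost every $v$ and every event $A$,
\begin{equation}\label{DOM}
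\PP_v(A)\leq e^{2S+S^2/2}\,\QQ_v(A).
\end{equation}
If $N\geq8S^2$, then furthermore
\begin{equation}\label{TV}
|\PP_v(A)-\QQ^*_v(A)|\leq S^{3/2}N^{-1/4}.
\end{equation}
\end{thm}

Note that $S$ depends only on $T$ and the energy per particle. At bounded energy per particle, \eqref{TV} identifies the joint law of all $N$ velocity paths over $o(N^{1/6})$ mean free times, while \eqref{DOM} transfers any upper bound on probabilities in the unmodified Kac model at a cost independent of $N$.

As an application, let $f$ be a probability density on $\TT^d\times\RR^d$ whose velocity marginal $f_0$ has a finite fourth moment. By \cite[Thm.~1.5]{LuM} there is a unique family of probability measures $(f_t)_{t\geq0}$ on $\RR^d$, starting at $f_0$ and conserving momentum and energy, which solves the homogeneous Boltzmann equation
\begin{equation}\label{BOLTZ}
\frac d{dt}\int\varphi\,df_t=\frac12\iiint\bigl[\varphi(v_1')+\varphi(v_2')-\varphi(v_1)-\varphi(v_2)\bigr]((v_1-v_2)\cdot\omega)_-\,d\omega\,df_t(v_1)\,df_t(v_2)
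\end{equation}
for all $\varphi\in\mathrm C_b^2(\RR^d)$. We write $\dist$ for the bounded Lipschitz distance between measures.

\begin{thm}\label{Thm3}
Take $\Lambda=f^{\otimes N}$, and let $\pi_t^{N,\rho}=\frac1N\sum_i\delta_{V_i^\rho(t/N)}$. There are numbers $\rho_N>0$ such that for all $T>0$ and $\eta>0$,
\begin{equation}
\lim_{N\to\infty}\ \sup_{\rho\leq\rho_N}\operatorname{Prob}\Bigl(\sup_{t\leq T}\dist(\pi_t^{N,\rho},f_t)>\eta\Bigr)=0 .
\end{equation}
\end{thm}

Neither smoothness nor Gaussian decay of $f$ is needed. On the other hand, our proof gives no bound on $\rho_N$, and says nothing about the Boltzmann-Grad scaling.

\subsection{Spaces of lattices}\label{LATSEC}

To describe $\PP_v$ we use spaces of lattices, as did Marklof and Str\"ombergsson \cite{Quasi} for free paths in quasicrystals: there a strongly correlated scatterer configuration is encoded by a single lattice in higher dimension, whose limit distribution is then found from unipotent dynamics on a homogeneous space. Here the scatterers are the moving particles themselves.

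Let $X=\ASL(d,\ZZ)\backslash\ASL(d,\RR)$ and $X_1=\SL(d,\ZZ)\backslash\SL(d,\RR)$ be the spaces of affine lattices and of lattices of covolume one, with invariant probability measures $\mu$ and $\mu_1$. Vectors in $\RR^d$ are rows, and $x_\perp\in\RR^{d-1}$ is $x$ without its first coordinate. Choose rotations $K(u)\in\SO(d)$, depending only on the direction of $u\neq0$, so that $uK(u)=\|u\|e_1$ and $K$ is smooth on the complement $\Omega$ of a closed ray from the origin. Set
\begin{equation}
\ve=\rho^d,\qquad D_\rho=\diag(\rho^{d-1},\rho^{-1},\ldots,\rho^{-1}),\qquad \fZ_\xi=(0,\xi)\times\scrB,
\end{equation}
and $\gamma(b)=\sqrt{1-\|b\|^2}$ for $b\in\scrB$. To a state $(q,v)$ and a pair $\alpha$ we attach the affine lattice
\begin{equation}\label{LDEF}
\scrL_\alpha(q,v)=(\ZZ^d-q_\alpha)K(v_\alpha)D_\rho .
\end{equation}
Under free motion, the encounter times of $\alpha$ form, up to scale, the cut-and-project set obtained from $\scrL_\alpha$ with window $\scrB$. The product of these $m=\binom N2$ lattices is an affine lattice in $\RR^{dm}$. It lies on the closed orbit $X^m$ of the block diagonal group $\ASL(d,\RR)^m$; compare \cite[Sec.~2.2]{Quasi}.

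Let $Y_0^\rho\in X^m$ be the family \eqref{LDEF} at time $0$. Denote by $t_k,\alpha_k,\omega_k,v^k$ the time, pair, normal and outgoing velocities of the $k$th collision, with $t_0=0$ and $v^0=v$. This collision changes the relative velocity of $\alpha_k$ and of the $2(N-2)$ {\em adjacent} pairs, which share one particle with $\alpha_k$. We record the lattice $\ZZ^dK(v^k_{\alpha_k})D_\rho$, followed in lexicographic order by the lattices \eqref{LDEF} of the adjacent pairs just after the collision, as a point
\begin{equation}
Y_k^\rho\in\scrY:=X_1\times X^{2(N-2)} .
\end{equation}
We equip $\scrY$ with $\nu=\mu_1\times\mu^{2(N-2)}$, and call $H_n^\rho=(v^0,Y_0^\rho,\ldots,Y_n^\rho)$ the {\em history}.

The collisions can be read off from a history $(v^0,Y_0,Y_1,\ldots)$ by the following recursion, which starts from $(\scrL^0_\alpha)_\alpha=Y_0$. Given $v^k$ and $(\scrL^k_\alpha)_\alpha$, let
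\begin{equation}\label{REC1}
\tau_k=\min\Bigl\{\frac{\xi-\ve\gamma(b)}{\|v^k_\alpha\|}\ :\ \alpha\text{ a pair},\ (\xi,b)\in\scrL^k_\alpha\cap\fZ_\infty\Bigr\}.
\end{equation}
The step is defined if there is a unique minimiser, which we denote by $\alpha_{k+1}$, $(\xi_{k+1},b_{k+1})$. Writing $\alpha=\alpha_{k+1}$, put
\begin{equation}\label{REC2}
t_{k+1}=t_k+\tau_k,\quad \omega_{k+1}=-(\gamma(b_{k+1}),b_{k+1})K(v^k_\alpha)^{-1},\quad v^{k+1}=R_{\alpha,\omega_{k+1}}v^k ,
\end{equation}
and $z_{k+1}=(\omega_{k+1}K(v_\alpha^{k+1}))_\perp\in\scrB$. The adjacent pairs take their new lattices from $Y_{k+1}$. With $\scrM$ the first component of $Y_{k+1}$, the remaining lattices are
\begin{equation}\label{REC3}
\scrL_\alpha^{k+1}=\scrM-(\ve\gamma(z_{k+1}),z_{k+1}),\qquad
\scrL_{\alpha'}^{k+1}=\scrL_{\alpha'}^k-\tau_k\|v^k_{\alpha'}\|e_1\quad(\alpha'\text{ disjoint from }\alpha).
\end{equation}
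To verify these formulas, note that $K(v_\alpha)D_\rho$ maps the ball of radius $\rho$ to the ellipsoid $\{\ve^{-2}\xi^2+\|b\|^2<1\}$, and maps the relative motion of $\alpha$ to motion along $e_1$ with speed $\|v_\alpha\|$.

\begin{thm}\label{Thm4}
Let $\Lambda$ be as in Theorem \ref{Thm1}. For every $n\geq0$ the history $H_n^\rho$ is defined with probability tending to one, and converges in distribution to $(v^0,Y_0,\ldots,Y_n)$, where the entries are independent, $Y_0$ has law $\mu^m$, and $Y_1,\ldots,Y_n$ have law $\nu$. The measure $\PP_v$ is the law of the path equal to $v^k$ on $[t_k,t_{k+1})$, obtained from $(v,Y_0,Y_1,\ldots)$ by the recursion \eqref{REC1}--\eqref{REC3} with $\ve=0$.
\end{thm}

\subsection{Plan of the paper}

Section \ref{EXSEC} discusses two special cases, and Section \ref{BASICSEC} collects elementary properties of the recursion. In Section \ref{DYNSEC} we prove that the lattices of different pairs are jointly equidistributed. The main difficulty is to show that the $2N-3$ lattices created in a collision are independent of the past. As in \cite{partII}, the source of randomness is the expansion of directions in a collision. Rather than following beams of trajectories, we construct in Section \ref{PERTSEC} an almost measure preserving map which rotates the $n$th normal by an angle of order $\ve$ and changes the earlier velocities only by $O(\ve^2)$. In the limit it becomes an ergodic unipotent flow acting on $Y_n$ alone. The four theorems are proved in Section \ref{PROOFSEC}.

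\section{Examples}\label{EXSEC}

\subsection{Two spheres}
If $N=2$ then $\scrY=X_1$, and for $k\geq1$ the point $(\xi_{k+1},b_{k+1})$ is the first point of $Y_k-(0,z_k)$ in $\fZ_\infty$. This is the Markov chain of free path lengths and impact parameters found in \cite{partII}. No lattice survives a collision. The same is true for $N=3$, where each collision creates three independent lattices although the three relative velocities are linearly dependent. For $N\geq4$ a lattice can survive arbitrarily many collisions of other particles.

\subsection{The first collision}\label{FIRSTSEC}
Let $F(\xi)=\mu\{\scrL:\scrL\cap\fZ_\xi=\emptyset\}$ be the limiting free path distribution of the periodic Lorentz gas. By Theorem \ref{Thm4},
\begin{equation}
\PP_v(t_1>t)=\prod_\alpha F(t\|v_\alpha\|).
\end{equation}
Since $F(\xi)\asymp\xi^{-1}$ as $\xi\to\infty$ \cite{GW,partIV}, this decays like $t^{-N(N-1)/2}$. The waiting time is not exponential, so for no finite $N$ is the limit a time-homogeneous Markov process in the velocities.

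\section{Elementary properties of the limit process}\label{BASICSEC}

For $\ve=0$ a pair receives new lattices of two kinds: a $\mu$-random affine lattice, or $\scrM-(0,z)$ with $\scrM$ a $\mu_1$-random lattice and $z\in\scrB$ determined by the past. Put $c=1$ in the first case and $c=1/\zeta(d)$ in the second. The point of the lattice in $\fZ_\infty$ with least first coordinate will be called its {\em clock}. Bounds of the following type appear in \cite{partIV}; we include a short proof.

\begin{lem}\label{CLOCKLEM}
In both cases, almost surely, the clock exists and is unique, and the lattice has no point on $\partial\fZ_\infty$ apart from $(0,-z)$ in the second case. The clock has a density $\Phi$ satisfying
\begin{equation}\label{PHIBOUND}
c(1-\sigma\xi)\leq\Phi(\xi,b)\leq c .
\end{equation}
\end{lem}

\begin{proof}
By Siegel's formula \cite{Siegel}, the points of a random affine lattice and the non-zero points of a random lattice have intensity one, and the primitive points have intensity $1/\zeta(d)$. Thus they almost surely avoid any given null set. This gives the claim about $\partial\fZ_\infty$, and shows that no two points have the same first coordinate. Similarly no non-zero dual vector is orthogonal to $e_1$. By Kronecker's theorem, rays parallel to $e_1$ are then dense modulo the underlying lattice, so the clock exists.

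Call a point {\em admissible} if it is any lattice point in the first case, or has the form $\ell-(0,z)$ with $\ell\in\scrM$ primitive in the second. By convexity the clock is admissible, and hence $\Phi\leq c$. If an admissible point $y=(\xi,b)\in\fZ_\infty$ is not the clock, there is a lattice point $y'\in\fZ_\xi$, and in the second case $y+(0,z)$ and $y'+(0,z)$ are linearly independent. Such pairs $(y,y')$ have intensity $c\,dy\,dy'$. In the first case this follows from Siegel's formula by unfolding the translation. In the second case it follows for $d\geq3$ by M\"obius inversion from the fact that linearly independent pairs of lattice vectors have intensity one \cite{Rogers}. Integrating over $y'\in\fZ_\xi$ gives the lower bound. In the second case with $d=2$ we have $\sigma=2$, and no such pair exists when $2\xi<1$, since a lattice triangle does not fit in a rectangle of area less than one.
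\end{proof}

We call a history $h=(v^0,Y_0,\ldots,Y_{n-1})$ {\em regular} if the recursion with $\ve=0$ determines $n$ collisions, and
\begin{enumerate}
\item[(R1)] $v^k_\alpha\in\Omega$ for all $\alpha$ and $0\leq k\leq n$;
\item[(R2)] for all $\alpha$ and $0\leq k<n$, the closure of $\fZ_{\tau_k\|v_\alpha^k\|}$ contains no point of $\scrL_\alpha^k$, except $(\xi_{k+1},b_{k+1})$ if $\alpha=\alpha_{k+1}$, and $(0,-z_k)$ if $k\geq1$ and $\alpha=\alpha_k$.
\end{enumerate}
Let $\scrR_n$ be the set of regular histories.

\begin{lem}\label{OPENLEM}
The set $\scrR_n$ is open. For every $h_0\in\scrR_n$ there is some $\eta>0$ such that, for $(\ve,h)$ near $(0,h_0)$ with $\ve\geq0$, the recursion determines $n$ collisions, the pairs $\alpha_k$ are constant, and $t_k,\omega_k,v^k$ are continuous in $(\ve,h)$. Moreover \emph{(R2)} holds there for the $2\eta$-neighbourhoods of the cylinders, with $(0,-z_k)$ replaced by $-(\ve\gamma(z_k),z_k)$.
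\end{lem}

\begin{proof}
Use induction on $k$. The points of a lattice in a bounded region vary continuously with the lattice. At $(0,h_0)$ all but the exceptional points have positive distance from the compact cylinders in (R2), and this persists under perturbation. The point $(\xi_{k+1},b_{k+1})$ remains in the open set $\fZ_\infty$, and $-(\ve\gamma(z_k),z_k)$ never enters it. Hence the minimiser in \eqref{REC1} remains unique and varies continuously. By (R1), so do the quantities in \eqref{REC2} and \eqref{REC3}.
\end{proof}

\begin{lem}\label{FULLLEM}
Let $v^0,Y_0,Y_1,\ldots$ be distributed as in Theorem \ref{Thm4}. Then for every $n\geq1$ we have $(v^0,Y_0,\ldots,Y_{n-1})\in\scrR_n$ almost surely, and $(v^n,\omega_n)$ has an absolutely continuous law.
\end{lem}

\begin{proof}
We use induction on $n$. A lattice given to $\alpha$ at time $t_k$, with clock $(\xi,b)$, schedules a collision of $\alpha$ at time $t_k+\xi/\|v^k_\alpha\|$. This time does not change until the lattice is replaced. Given the earlier lattices, the new clocks are independent and have densities, so almost surely all scheduled times are distinct. With Lemma \ref{CLOCKLEM} this shows that the $n$th collision is determined and that (R2) holds.

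Furthermore $v^0$ and the clocks of $Y_0,\ldots,Y_{n-1}$ have a joint density. Since $b_1,\ldots,b_n$ come from distinct clocks, which can be selected in finitely many ways, $(v^0,b_1,\ldots,b_n)$ has a density. For given earlier data and given $\alpha_k$, the map $b_k\mapsto\omega_k$ is a diffeomorphism onto a hemisphere. Hence $(v^0,\omega_1,\ldots,\omega_n)$ has a density. For fixed pairs and normals the map $v^0\mapsto v^n$ is orthogonal. Thus $(v^n,\omega_n)$ has a density, which also gives (R1).
\end{proof}

\section{Dynamics on products of spaces of lattices}\label{DYNSEC}

We start from the following special case of \cite[Thms.~4.1 and 4.7]{Quasi}, in which the internal space is trivial; it goes back to \cite{partI}.

\begin{thm}\label{EQUI}
If $(r,u)$ has an absolutely continuous law on $\TT^d\times\RR^d$, then the laws of $\ZZ^dK(u)D_\rho$ and $(\ZZ^d-r)K(u)D_\rho$ converge to $\mu_1$ and $\mu$, respectively, as $\rho\to0$.
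\end{thm}

Whenever such a limit is the same for every absolutely continuous law, the lattices become independent of the underlying random variables, because a test function of the latter can be absorbed in the density. We use this without further comment.

For $x\in\RR^{d-1}$ let $U(x)=\bigl(\begin{smallmatrix}1&x\\0&1_{d-1}\end{smallmatrix}\bigr)\in\SL(d,\RR)$.

\begin{lem}\label{SHEARLEM}
Let $u$ range over a compact subset of $\Omega$ and $w$ over a bounded set, and suppose $\tilde u=u+\ve w+O(\ve^2)$ and $\tilde r=r+O(\rho\ve)$. Then
\begin{equation}
(\ZZ^d-\tilde r)K(\tilde u)D_\rho=(\ZZ^d-r)K(u)D_\rho\,U(x)g,\qquad x=-\frac{(wK(u))_\perp}{\|u\|},
\end{equation}
where $g\in\ASL(d,\RR)$ is within $O(\ve)$ of the identity, and $g\in\SL(d,\RR)$ if $\tilde r=r$. We have $x=0$ only if $w\in\RR u$.
\end{lem}

\begin{proof}
Write $K(\tilde u)=K(u)(1+\ve A+O(\ve^2))$. Differentiating $\|u\|^{-1}uK(u)=e_1$ gives $e_1A=(0,x)$. The map $B\mapsto D_\rho^{-1}BD_\rho$ multiplies the off-diagonal entries of the first row by $\ve^{-1}$ and those of the first column by $\ve$, and fixes all others. Hence $K(\tilde u)D_\rho=K(u)D_\rho(U(x)+O(\ve))$. Finally $(\tilde r-r)K(\tilde u)D_\rho=O(\ve)$.
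\end{proof}

Let $Z$ be a product of $l$ copies of $X$ or $X_1$, with product measure $\mu_Z$. For $x\in(\RR^{d-1})^l$ we let $U(x)$ act on $Z$ componentwise. The next lemma is a form of the classical disjointness, in the sense of \cite{Furstenberg}, of ergodic systems from the identity.

\begin{lem}\label{DISJLEM}
Let $(A,B)$ be random variables with $B\in Z$, and let $x=x(A)\in(\RR^{d-1}\setminus\{0\})^l$. Assume that
\begin{enumerate}
\item[(i)] the law of $(x,B)$ is absolutely continuous with respect to $\kappa\times\mu_Z$ for some probability measure $\kappa$;
\item[(ii)] $(A,BU(sx))$ has the same law as $(A,B)$ for every $s\in\RR$.
\end{enumerate}
Then $B$ has law $\mu_Z$ and is independent of $A$.
\end{lem}

\begin{proof}
The group $\SL(d,\RR)$ is transitive on $X_1$, and is ergodic on $X$ because $\SL(d,\ZZ)$ is ergodic on $\TT^d$. By the Howe-Moore theorem \cite{HM}, its non-trivial unipotent one-parameter subgroups are mixing on both spaces. So for fixed $x$ with non-zero components, the flow $U(sx)$ is mixing on $Z$. Let $\varphi\in\mathrm C_c(Z)$. By Birkhoff's theorem, Fubini's theorem and (i), we have $R^{-1}\int_0^R\varphi(BU(sx))\,ds\to\int\varphi\,d\mu_Z$ almost surely as $R\to\infty$. Multiply by a bounded function $\psi(A)$ and take expectations. By (ii) we obtain $\EE[\psi(A)\varphi(B)]=\EE[\psi(A)]\int\varphi\,d\mu_Z$.
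\end{proof}

\begin{lem}\label{ONELEM}
Fix distinct $u_1,\ldots,u_l\in\RR^d$, signs $\varsigma_j=\pm1$, and points $r_j^\rho\in\TT^d$ which converge as $\rho\to0$. If $(r,u)$ has an absolutely continuous law, then the joint law of
\[
\scrL_j=(\ZZ^d-\varsigma_j(r-r_j^\rho))K(\varsigma_j(u-u_j))D_\rho,\qquad j=1,\ldots,l,
\]
converges to $\mu^l$.
\end{lem}

\begin{proof}
The case $l=1$ follows from Theorem \ref{EQUI} and the continuity of translations in $\mathrm L^1$. It also gives tightness for all $l$. For $l\geq2$, let $(A,B)$ be a limit in distribution, along a subsequence, of $((u,\scrL_l),(\scrL_1,\ldots,\scrL_{l-1}))$. By induction, $B$ has law $\mu^{l-1}$ and is independent of $u$.

Now replace $u$ by $u+\ve s(u-u_l)$. This changes the law of $(r,u)$ by $o(1)$ in total variation, and leaves $\scrL_l$ unchanged. By Lemma \ref{SHEARLEM} it multiplies $\scrL_j$, $j<l$, by $U(sx_j(u))(1+O(\ve))$, where $x_j(u)\neq0$ unless $u$ lies on the line through $u_j$ and $u_l$. Thus Lemma \ref{DISJLEM} applies, and $B$ is independent of $A$.
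\end{proof}

For $\alpha=(i,j)$ we parametrise the states with $q_i=q_j+\rho\omega$ by the points $((q_l)_{l\neq i},\omega,v)$ of a space $\Sigma_\alpha$ which does not depend on $\rho$. Regarding such a state as an outgoing collision of $\alpha$, we obtain a point $Y^\rho\in\scrY$ as in Section \ref{LATSEC}.

\begin{prop}\label{STATIC}
Under any absolutely continuous probability measure on $(\TT^d\times\RR^d)^N$, the law of $Y_0^\rho$ converges to $\mu^m$. Under any absolutely continuous probability measure on $\Sigma_\alpha$, the law of $Y^\rho$ converges to $\nu$.
\end{prop}

\begin{proof}
For the first claim, condition on particles $1,\ldots,N-1$. This fixes the lattices of all pairs not containing $N$. Almost surely the conditional law of $(q_N,v_N)$ is absolutely continuous and $v_1,\ldots,v_{N-1}$ are distinct. By Lemma \ref{ONELEM} the conditional law of the remaining lattices tends to $\mu^{N-1}$. The claim follows by dominated convergence and induction on $N$. For the second claim, remove the particles other than $i,j$ one at a time in the same way, using Lemma \ref{ONELEM} with the velocities $v_i,v_j$ and the points $q_j+\rho\omega$, $q_j$. Theorem \ref{EQUI} applies to the last lattice $\ZZ^dK(v_\alpha)D_\rho$.
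\end{proof}

\section{Rotating the normal of a collision}\label{PERTSEC}

Fix $n\geq1$, a compact set $\scrC\subset\scrR_n$, a number $s\in\RR$ and an antisymmetric $d\times d$ matrix $J\neq0$. Implied constants may depend on these. Let $\scrD_\rho$ be the set of initial data with $H^\rho_{n-1}\in\scrC$. By Lemma \ref{OPENLEM} and compactness, for small $\rho$ every trajectory from $\scrD_\rho$ has an $n$th collision, and its data $(\alpha_k,t_k,\omega_k,v^k)_{k\leq n}$ lie in a fixed compact set on which
\begin{equation}\label{NONDEG}
\tau_{k-1}>0,\qquad v^{k-1}_{\alpha_k}\cdot\omega_k<0\qquad(1\leq k\leq n).
\end{equation}

\begin{prop}\label{PERT}
For small $\rho$ there is a map $\Psi$ from $\scrD_\rho$ to phase space, of the form $\Psi(q,v)=(q+O(\rho\ve),v)$, with the following properties.
\begin{enumerate}
\item[(i)] The first $n$ collisions of $\Psi(q,v)$ involve the same pairs as those of $(q,v)$, and the positions at corresponding collisions differ by $O(\rho\ve)$. The velocities after the $k$th collision differ by $O(\ve^2)$ for $k<n$, and the $n$th normal is $\omega_n\exp(\ve sJ)$.
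\item[(ii)] For each $v$, the map $\Psi(\cdot,v)$ is injective, and is locally the restriction of a diffeomorphism with Jacobian $1+O(\ve)$.
\end{enumerate}
\end{prop}

We first set up equations for nearby trajectories. Lift the trajectory of $(q,v)\in\scrD_\rho$ to $\RR^{dN}$ and put $Q(t)=\rho^{d-1}q(\rho^{1-d}t)$. This broken line has velocity $v^k$ on $(t_k,t_{k+1})$, and $Q_{\alpha_k}(t_k)=\ell_k+\ve\omega_k$ with $\ell_k\in\rho^{d-1}\ZZ^d$. Consider a parameter
\[
p=(a,\theta_1,\beta_1,\ldots,\theta_n,\beta_n),\qquad a\in\RR^{dN},\quad\theta_k\in\RR,\quad\beta_k\in\omega_k^\perp,
\]
and set
\begin{equation}
\tilde t_k=t_k+\ve\theta_k,\qquad
\tilde\omega_k=\frac{\omega_k+\ve\beta_k}{\|\omega_k+\ve\beta_k\|}\quad(k<n),\qquad
\tilde\omega_n=\frac{\omega_n+\beta_n}{\|\omega_n+\beta_n\|}.
\end{equation}
Note the different scaling of the last normal. Let $\tilde Q$ be the broken line which starts at $Q(0)+\ve a$ with velocity $\tilde v^0=v^0$, and whose velocity changes to $\tilde v^k=R_{\alpha_k,\tilde\omega_k}\tilde v^{k-1}$ at time $\tilde t_k$. Write $\tilde v^k=v^k+\ve w^k$ for $k<n$, and $\tilde Q(\tilde t_k)=Q(t_k)+\ve y^k$ for $k\leq n$. Then $w^0=0$, $y^0=a$ and, with $\theta_0=0$,
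\begin{align}
w^k&=R_{\alpha_k,\tilde\omega_k}w^{k-1}+\ve^{-1}(R_{\alpha_k,\tilde\omega_k}-R_{\alpha_k,\omega_k})v^{k-1}&&(1\leq k<n),\label{WREC}\\
y^{k+1}&=y^k+\tau_kw^k+(\theta_{k+1}-\theta_k)\tilde v^k&&(0\leq k<n).\label{YREC}
\end{align}
The contact condition $\tilde Q_{\alpha_k}(\tilde t_k)=\ell_k+\ve\tilde\omega_k$ is the vanishing of
\begin{equation}
E_k=y^k_{\alpha_k}-(\tilde\omega_k-\omega_k).
\end{equation}
We will parametrise the solutions by the time and place of the last collision. With $\alpha_n=(i,j)$, put
\begin{equation}
\chi=(\theta_n,\beta_n,(y^n_l)_{l\neq i}),\qquad G_\ve(p)=(E_1,\ldots,E_n,\chi).
\end{equation}
Thus $G_\ve$ is a map between spaces of dimension $dN+dn$, and $G_\ve(0)=0$.

\begin{lem}\label{IFTLEM}
There is a ball about $0$, of radius independent of $(q,v)\in\scrD_\rho$ and of small $\rho$, on which $G_\ve$ is a diffeomorphism onto its image. For $\chi$ in a ball of fixed radius, the equations $E_1=\cdots=E_n=0$ have there a unique solution $p(\chi)=O(\|\chi\|)$. Its component $a(\chi)$ satisfies
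\begin{equation}\label{JAC}
\det a'(0)\neq0,\qquad \det a'(\chi)=(1+O(\|\chi\|))\det a'(0).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{WREC} and \eqref{YREC}, $G_\ve(p)$ is a smooth function of $\ve$, $p$ and the data $(t_k,\omega_k,v^k)$, up to and including $\ve=0$. It does not involve the $\ell_k$. By compactness and the inverse function theorem, the first two claims follow if $G_0'(0)$ is injective whenever \eqref{NONDEG} holds. We prove this using the monotone quadratic form familiar from semi-dispersing billiards \cite{SC}.

For $\ve=0$, both $w^k$ and $y^k$ are linear in $p$. If $G_0'(0)p=0$, then
\[
\theta_n=0,\qquad\beta_n=0,\qquad y^n=0,\qquad y^k_{\alpha_k}=0\quad(1\leq k<n).
\]
Conservation of energy gives $v^k\cdot w^k=0$. By conservation of momentum, $w^k-w^{k-1}$ has opposite components at the two particles of $\alpha_k$, and it vanishes elsewhere. It is therefore orthogonal to $y^k$. So \eqref{YREC} yields
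\[
w^k\cdot y^{k+1}=w^{k-1}\cdot y^k+\tau_k\|w^k\|^2\qquad(1\leq k<n).
\]
Summing, and using $w^0=0$ and $y^n=0$, we find that all $w^k$ vanish. Now \eqref{WREC} reads $(u\cdot\beta_k)\omega_k+(u\cdot\omega_k)\beta_k=0$ with $u=v^{k-1}_{\alpha_k}$, so $\beta_k=0$ by \eqref{NONDEG}. Finally, if $y^{k+1}=0$ and $\theta_{k+1}=0$, then $y^k=\theta_kv^k$ by \eqref{YREC}. For $k\geq1$ the condition $y^k_{\alpha_k}=0$ forces $\theta_k=0$. Descending from $k=n-1$ to $k=0$ we obtain $p=0$.

For \eqref{JAC}, write $E=(E_1,\ldots,E_n)$. The chain rule gives
\[
\det a'(\chi)=\frac{\det\partial(E,a)/\partial p}{\det G_\ve'(p)}\qquad\text{at }p=p(\chi).
\]
The denominator equals $(1+O(\|\chi\|))\det G_\ve'(0)$. Since $E_k$ depends only on $a$ and on $\theta_l,\beta_l$ with $l\leq k$, the numerator is, up to a fixed sign, the product of the determinants of $\partial E_k/\partial(\theta_k,\beta_k)$. Here $\partial E_k/\partial\theta_k=\tilde v^{k-1}_{\alpha_k}$ and $\partial E_k/\partial\beta_k=-\partial\tilde\omega_k/\partial\beta_k$. Hence the numerator is, again up to a fixed sign,
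\[
\ve^{(d-1)(n-1)}\prod_{k=1}^n\bigl(v^{k-1}_{\alpha_k}\cdot\omega_k+O(\|\chi\|)\bigr),
\]
and \eqref{JAC} follows from \eqref{NONDEG}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PERT}]
Let $\scrT$ be the map of the coordinates $\chi$ which changes only $\beta_n$, and does so by replacing $\tilde\omega_n$ with $\tilde\omega_n\exp(\ve sJ)$. Then $\scrT(0)=O(\ve)$, and $\det\scrT'=1+O(\ve)$ near $0$. We define $\Psi(q,v)$ as the initial state of the broken line $\tilde Q$ with parameter $p(\scrT(0))$. This parameter is $O(\ve)$, and hence so are all $w^k$ and $y^k$. Since $\rho^{1-d}\ve^2=\rho\ve$, claim (i) follows once we know that $\tilde Q$ is a true trajectory on $[0,t_n]$.

By the last part of Lemma \ref{OPENLEM} and compactness, there is a fixed $\eta>0$ such that
\[
\|Q_\alpha(t)-\ell\|\geq(1+\eta)\ve\qquad(0\leq t\leq t_n,\ \ell\in\rho^{d-1}\ZZ^d),
\]
unless $(\alpha,\ell)=(\alpha_k,\ell_k)$ and $t=t_k+O(\ve)$ for some $k$. Indeed, a violation with $t\in[t_k,t_{k+1}]$ gives a point of $\scrL^k_\alpha$ within distance $2\eta$ of the cylinder in (R2), and this must be an exceptional point. As $\tilde Q(t)=Q(t)+O(\ve^2)$, contacts along $\tilde Q$ can occur only in these exceptional cases. There $\tilde Q_{\alpha_k}-\ell_k$ runs along a straight line to $\ve\tilde\omega_k$, with $\tilde v^{k-1}_{\alpha_k}\cdot\tilde\omega_k<0$, and leaves along the reflected line. It thus meets the closed ball of radius $\ve$ only at time $\tilde t_k$. This proves (i).

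Suppose $\Psi(q',v)=\Psi(q,v)$, and lift both trajectories next to one lift of their common image. Their rescaled starting points, and their collision times and normals for $k<n$, differ by $O(\ve^2)$. They have the same $t_n$, $\omega_n$ and $Q_l(t_n)$, $l\neq i$. So the trajectory of $(q',v)$ solves the equations $E=0$ based at $(q,v)$, with $p=O(\ve)$ and $\chi=0$. Lemma \ref{IFTLEM} gives $p=0$, and $\Psi$ is injective.

Finally fix $\rho$, and let $(q',v)\in\scrD_\rho$ be sufficiently close to $(q,v)$. The first $n$ collisions are transversal and there are no other contacts, so they depend continuously on the initial data. Hence $(q',v)$ corresponds to $p(\chi)$ for some $\chi$ with $\|\chi\|<\ve$. Its image under $\Psi$ solves the equations based at $(q,v)$, with $p=O(\ve)$ and final coordinates $\scrT(\chi)$. By uniqueness it corresponds to $p(\scrT(\chi))$. In the affine coordinate $a$, the map $\Psi(\cdot,v)$ is therefore locally $a(\chi)\mapsto a(\scrT(\chi))$. By \eqref{JAC} its Jacobian is $1+O(\ve)$.
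\end{proof}

\section{Proof of the limit theorems}\label{PROOFSEC}

\subsection{Proof of Theorem \ref{Thm4}}

We prove the convergence of $H_n^\rho$; the statement about $\PP_v$ is established in the next subsection. By approximation in $\mathrm L^1$ we may assume that $\Lambda$ has a continuous density $\lambda\leq C$ supported in $\{\|v\|\leq C\}$. The flux of Lebesgue measure through the outgoing collision states of $\alpha$ is $\rho^{d-1}(v_\alpha\cdot\omega)_+\,d\omega\,dv\prod_{l\neq i}dq_l$ per unit of unscaled time. Since Lebesgue measure and $\|v\|$ are conserved, we have for every measurable $\varphi\geq0$ on $\Sigma_\alpha$
\begin{equation}\label{FLUX}
\int\sum_{k:\,t_k<T,\ \alpha_k=\alpha}\varphi(\text{$k$th collision})\,d\Lambda\leq CT\int_{\Sigma_\alpha\cap\{\|v\|\leq C\}}\varphi\,(v_\alpha\cdot\omega)_+\,d\omega\,dv\prod_{l\neq i}dq_l .
\end{equation}

We use induction on $n$. The case $n=0$ is the first part of Proposition \ref{STATIC}. Assume the result for $n-1$. By Lemmas \ref{OPENLEM} and \ref{FULLLEM}, the $n$th collision exists with probability tending to one, and $(\alpha_n,t_n,\omega_n,v^n)$ converges jointly with $H_{n-1}^\rho$. In particular $t_n$ is tight. By \eqref{FLUX} and the second part of Proposition \ref{STATIC}, for bounded continuous $\varphi\geq0$,
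\begin{equation}\label{ACBOUND}
\limsup_{\rho\to0}\int_{\{t_n<T,\ \alpha_n=\alpha\}}\varphi(\omega_n,v^n,Y_n^\rho)\,d\Lambda
\leq CT\int_{\|v\|\leq C}\varphi(\omega,v,Y)(v_\alpha\cdot\omega)_+\,d\omega\,dv\,d\nu(Y).
\end{equation}
Hence $Y_n^\rho$ is tight. Let $(A,B)$ be a limit in distribution of $(H_{n-1}^\rho,Y_n^\rho)$ along a subsequence. We must show that $B$ has law $\nu$ and is independent of $A$, and we do so by Lemma \ref{DISJLEM}.

Given a regular history, write $\alpha_n=(i,j)$ and $u=v^{n-1}_{\alpha_n}$. Let $\delta\in\RR^{dN}$ be the derivative of $R_{\alpha_n,\omega_n\exp(sJ)}v^{n-1}$ at $s=0$. Thus
\[
\delta_j=-\delta_i=(u\cdot\omega_nJ)\,\omega_n+(u\cdot\omega_n)\,\omega_nJ,
\]
and the other components vanish. Let $x$ have the components $-(\delta_\alpha K(v^n_\alpha))_\perp/\|v^n_\alpha\|$, where $\alpha$ runs through $\alpha_n$ and the adjacent pairs. It is a function of $(\alpha_n,\omega_n,v^n)$, and is continuous on $\scrR_n$. Condition (i) of Lemma \ref{DISJLEM} therefore follows from \eqref{ACBOUND}.

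All components of $x(A)$ are almost surely non-zero. Indeed, by Lemma \ref{FULLLEM} we have $\omega_nJ\neq0$, and so $\delta_i\neq0$. The vector $\delta_{\alpha_n}=2\delta_i$ is orthogonal to $v^n_{\alpha_n}$, because a collision preserves the relative speed. For an adjacent pair $\alpha$, the vector $\delta_\alpha=\pm\delta_i$ does not depend on the velocity of the third particle. By Lemma \ref{FULLLEM} it is almost surely not parallel to $v^n_\alpha$.

It remains to check condition (ii). Let $0\leq\varphi\in\mathrm C_c(\scrR_n\times\scrY)$ and put $\varphi_s(h,Y)=\varphi(h,YU(sx(h)))$. Apply Proposition \ref{PERT}, with $\scrC$ the projection to $\scrR_n$ of the support of $\varphi$. The map $\Psi$ fixes $v^0$. By Lemma \ref{SHEARLEM} with $w=0$, it multiplies each lattice in $H^\rho_{n-1}$ by an element $1+O(\ve)$. It changes $v^n$ to $v^n+\ve s\delta+O(\ve^2)$, and so multiplies $Y_n^\rho$ by $U(sx)(1+O(\ve))$. By uniform continuity,
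\[
\varphi(H_n^\rho\circ\Psi)=\varphi_s(H_n^\rho)+o(1),\qquad\lambda\circ\Psi=\lambda+o(1),
\]
uniformly on $\scrD_\rho$. This set has bounded Lebesgue measure, and $\varphi_s(H_n^\rho)$ vanishes outside it. Restricting the integral to the image of $\Psi$ and changing variables for each fixed $v$, we get
\[
\int\varphi(H_n^\rho)\,\lambda\,dq\,dv\geq(1-O(\ve))\int_{\scrD_\rho}\varphi(H_n^\rho\circ\Psi)\,(\lambda\circ\Psi)\,dq\,dv
=\int\varphi_s(H_n^\rho)\,\lambda\,dq\,dv+o(1).
\]
Hence $\EE\varphi(A,B)\geq\EE\varphi(A,BU(sx))$ for all such $\varphi$. Both laws are probability measures on $\scrR_n\times\scrY$, so they are equal. Lemma \ref{DISJLEM} now completes the induction.

\subsection{Proof of Theorem \ref{Thm1}}

By the previous subsection and Lemmas \ref{OPENLEM} and \ref{FULLLEM}, the sequence $(t_k,v^k)_{k\leq n}$ converges in distribution, for each $n$, to the one produced by the recursion with $\ve=0$. If $\Lambda$ has a bounded density of compact support, then \eqref{FLUX} with $\varphi=1$ shows that the expected number of collisions before time $T$ is $O(T)$, uniformly in $\rho$. In the limit, therefore, $t_n<T$ has probability $O(T/n)$. It follows that, for almost every $v^0$, we have $t_n\to\infty$ almost surely. So the recursion defines a law $\PP_v$ on piecewise constant paths on $[0,\infty)$. The limiting jump times are strictly increasing and tend to infinity, and hence convergence of the jump times and values implies convergence in the Skorokhod topology.

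\subsection{Proof of Theorem \ref{Thm2}}

For each pair $\alpha$, cut $[0,T/N]$ at the collisions involving at least one of its particles. We call the resulting intervals the {\em episodes} of $\alpha$. On an episode $I$ the vector $v_\alpha$ is constant, and we put $\xi_I=|I|\,\|v_\alpha\|$. An episode is {\em linked} if it begins with a collision of $\alpha$ itself. It is {\em complete} if it ends with such a collision, whose impact parameter we then denote by $b_I$.

At any time a particle belongs to at most one linked episode and at most one complete episode. Since $\sum_i\|v_i\|\leq\sqrt N\|v\|$ and $\|v\|$ is conserved,
\begin{equation}\label{SUM1}
\sum_{I\text{ linked}}\sigma\xi_I\leq S,\qquad\sum_{I\text{ complete}}\sigma\xi_I\leq S .
\end{equation}
Also $\sum_\alpha\|v_\alpha\|^2\leq N\|v\|^2$, so the Cauchy-Schwarz inequality gives
\begin{equation}\label{SUM2}
\sum_I(\sigma\xi_I)^2\leq\sigma^2\sum_\alpha\Bigl(\int_0^{T/N}\|v_\alpha\|\,dt\Bigr)^2\leq S^2 .
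\end{equation}

Under $\PP_v$ every episode has its own clock, drawn when it begins. Let $\Phi_I$ and $c_I$ be the density and the constant from Lemma \ref{CLOCKLEM}, and let $F_I(\xi)=1-\int_{\fZ_\xi}\Phi_I$. These depend only on the collisions up to the start of $I$. A given record $(\alpha_k,t_k,b_k)_{k\leq n}$ of all collisions in $[0,T/N]$ occurs precisely when the clock of each complete episode equals $(\xi_I,b_I)$, and the clock of each other episode has first coordinate greater than $\xi_I$. The map from $(t_k)$ to the $\xi_I$ of the complete episodes is triangular, with diagonal entries $\|v^{k-1}_{\alpha_k}\|$. The record thus has density
\begin{equation}\label{DENS}
\prod_{I\text{ complete}}\Phi_I(\xi_I,b_I)\prod_{I\text{ not complete}}F_I(\xi_I)
\end{equation}
with respect to $\prod_k\|v^{k-1}_{\alpha_k}\|\,dt_k\,db_k$. The map $b\mapsto\omega$ in \eqref{REC2} carries $\|v_\alpha\|\,db$ to \eqref{KACRATE}. Hence the corresponding density under $\QQ_v$ is $\prod_Ie^{-\sigma\xi_I}$.

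By \eqref{PHIBOUND} every factor in \eqref{DENS} is at most one. If $I$ is not linked, then $c_I=1$ and
\[
F_I(\xi)\leq1-\sigma\xi+\tfrac12(\sigma\xi)^2\leq e^{-\sigma\xi+(\sigma\xi)^2/2}.
\]
We use the first bound for the episodes which are linked or complete, and the second for all others. By \eqref{SUM1} and \eqref{SUM2}, the ratio of the two densities is at most $e^{2S+S^2/2}$. This proves \eqref{DOM}.

Now let $N\geq8S^2$. Since $\|v_\alpha\|\leq\sqrt2\|v\|$, we have $\sigma\xi_I\leq S\sqrt{2/N}\leq\frac12$ for all $I$. Consider a pair $\alpha$ whose current episode $I$ has lasted a time $\xi/\|v_\alpha\|$. By \eqref{DENS}, its collision rate under $\PP_v$, given the record so far, is $\|v_\alpha\|\Phi_I(\xi,b)F_I(\xi)^{-1}db$. Under $\QQ_v^*$ it is $c_I\|v_\alpha\|\,db$. By \eqref{PHIBOUND}, the ratio $r_I(\xi,b)$ of these rates lies between $1-\sigma\xi$ and $(1-\sigma\xi)^{-1}$, so $|r_I-1|\leq2\sigma\xi$. The likelihood formula for marked point processes \cite[Sec.~7.3]{DVJ} shows that the relative entropy of the record under $\PP_v$, with respect to its law under $\QQ^*_v$, equals
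\[
\EE\sum_Ic_I\int_{\fZ_{\xi_I}}(r_I\log r_I-r_I+1)\,d\xi\,db .
\]
Since $r\log r-r+1\leq(r-1)^2$, this is at most
\[
\frac43\,\EE\sum_I(\sigma\xi_I)^3\leq\frac{4\sqrt2}3\,\frac{S^3}{\sqrt N}\leq\frac{2S^3}{\sqrt N},
\]
by \eqref{SUM2}. Pinsker's inequality gives \eqref{TV}.

\subsection{Proof of Theorem \ref{Thm3}}

For a path $V$ in $\RR^{dN}$, let $\pi_t$ be the empirical measure of $V(t/N)$, and set
\[
W=\int_0^\infty e^{-T}\min\Bigl(1,\sup_{t\leq T}\dist(\pi_t,f_t)\Bigr)\,dT .
\]
For Kac's process with initial law $f_0^{\otimes N}$ we have $W\to0$ in probability. This is the classical law of large numbers \cite{Sznitman}, and we recall the argument, which is valid for all $d\geq2$. Put $\langle u\rangle=(1+\|u\|^2)^{1/2}$ and $M_k(t)=\int\langle u\rangle^kd\pi_t(u)$, so that $M_2$ is constant. A collision increases $\langle v_i\rangle^4+\langle v_j\rangle^4$ by at most $2\langle v_i\rangle^2\langle v_j\rangle^2$. The drift of $M_4$ is therefore at most $2\sigma M_2M_3\leq2\sigma M_2M_4$. Thus $e^{-2\sigma M_2t}M_4(t)$ is a supermartingale, and $\sup_{t\leq T}M_4(t)$ is tight. For bounded $\varphi$, the measures $\pi_t$ satisfy the integrated form of \eqref{BOLTZ} up to a martingale whose variance, given the initial data, is $O(TM_2/N)$. Hence $(\pi_t)$ is tight, and every limit point is a continuous solution of \eqref{BOLTZ} which starts at $f_0$ and conserves momentum and energy. By uniqueness it equals $(f_t)$.

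For fixed $T$, the quantity $S=\sigma T\|v\|/\sqrt N$ converges in probability to a constant under $f_0^{\otimes N}$. So \eqref{DOM} shows that $W\to0$ in probability also under $\int\PP_v\,df_0^{\otimes N}(v)$. For fixed $N$, the functional $W$ is bounded and continuous in the Skorokhod topology. By Theorem \ref{Thm1} we can thus choose $\rho_N>0$ so that, for all $\rho\leq\rho_N$, the expectation of $W(V^\rho)$ is within $1/N$ of its limit as $\rho\to0$. Then $\sup_{\rho\leq\rho_N}\EE W(V^\rho)\to0$ as $N\to\infty$, which proves the theorem.

\end{document}
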